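\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\re}{Re}

\title{The Sharp Upper Bound for Nodal Sets of Neumann Eigenfunctions on $C^1$, Convex and Quasiconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

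\begin{document}
\maketitle

\begin{abstract}
We prove that the nodal set of a Neumann Laplace eigenfunction with eigenvalue $\lambda$ has $(n-1)$-dimensional measure at most $C\sqrt\lambda$ in a class of bounded Lipschitz domains of $\R^n$. The class contains all $C^1$ domains, all convex domains and all domains with small local Lipschitz constant. The main step is an almost monotonicity theorem for the doubling index under the Neumann condition.
\end{abstract}

\section{Introduction}

This paper concerns the size of the nodal set $Z(u)=\{x\in\Omega:u(x)=0\}$ of a Neumann eigenfunction when $\partial\Omega$ has no bounded curvature and may have corners. Roughly, a domain is \emph{$(L,\delta)$-quasiconvex} if it is Lipschitz with constant $L$ and has a local supporting hyperplane at each boundary point, up to an angle $\delta$. Definition \ref{def:qc} makes this precise. We prove the following.

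\begin{theorem}\label{main}
For $n\ge2$ and $L\ge1$ there is $\delta=\delta(n,L)>0$ with the following property. Let $\Omega\subset\R^n$ be a bounded $(L,\delta)$-quasiconvex domain, and let $u_\lambda\not\equiv0$ be a real weak solution of $\Delta u_\lambda+\lambda u_\lambda=0$ in $\Omega$, $\partial_\nu u_\lambda=0$ on $\partial\Omega$. Then
\[
\cH^{n-1}(Z(u_\lambda))\le C(\Omega)\sqrt\lambda .
\]
In particular, this holds in every bounded $C^1$ domain, every bounded convex domain, and every bounded Lipschitz domain whose local Lipschitz constant is below a dimensional threshold.
\end{theorem}

The functions $\cos(k\pi x_1)$ on the unit cube show that the order is sharp. Chen and Yang \cite{CY} proved the estimate for $C^{1,1}$ domains; see also Fazliani \cite{Fa}. In that case one can flatten the boundary and reflect, and the resulting equation has Lipschitz coefficients. Below $C^{1,1}$ the coefficients are too rough for unique continuation. As Cai, Zhu and Zhuge \cite{CZZ} explain, this has kept the higher-dimensional Neumann theory at $C^{1,1}$ since the work of Adolfsson and Escauriaza \cite{AE}.

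Our new ingredient, in Section \ref{sec:blowup}, is a proof of almost monotonicity of the doubling index that uses no frequency function. A Carleman estimate with a weight singular at the boundary shows that a failure of almost monotonicity must be visible in a thin boundary layer. Blowing up there gives an exponentially decaying Neumann solution in a convex domain, and we prove that no such solution exists. We then count zeros by the scheme of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}, also used in \cite{CY}. We modify it so that monotonicity is needed only for large indices.

The question goes back to Yau, who conjectured that the nodal measure on a closed smooth manifold is comparable to $\sqrt\lambda$. Donnelly and Fefferman \cite{DF88} established this for analytic metrics. In the smooth category Logunov proved the lower bound \cite{Lo2} and a polynomial upper bound \cite{Lo1}. The recent preprint \cite{OA} presents smooth counterexamples to the sharp upper bound in dimensions three and four.

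With a boundary, the analytic case was settled in \cite{DF90}. For Dirichlet eigenfunctions of Euclidean domains, the sharp upper bound is known for small Lipschitz constant \cite{LMNN}, for quasiconvex domains by Zhu and Zhuge \cite{ZZ}, and for polytopes by Cai and Zhuge \cite{CZ}. Theorem \ref{main} is the Neumann counterpart of \cite{LMNN,ZZ}. Liu, Tian and Yang \cite{LTY} recently obtained the sharp bound for Robin eigenfunctions, uniformly in the positive parameter, again in $C^{1,1}$ domains. Below $C^{1,1}$, the closest result we know is \cite{CZZ}. It gives doubling and level set estimates for Neumann solutions of $\operatorname{div}(A\nabla u)=0$ in planar $C^{1,\alpha}$ or convex domains, by means of the stream function. We do not treat Robin conditions or arbitrary Lipschitz domains.

Section \ref{sec:prelim} describes the domains and collects local estimates. Section \ref{sec:doubling} states the almost monotonicity theorem and a local nodal bound. The first is proved in Section \ref{sec:blowup}, and the second in Sections \ref{sec:nodal} and \ref{sec:local}. Section \ref{sec:eigen} deduces Theorem \ref{main}.

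\section{Preliminaries}\label{sec:prelim}

The local theory is developed in $\R^d$, $d\ge2$, and will be applied with $d=n+1$. We write $x=(x',x_d)$ and $B_r=B(0,r)$. The distance to the boundary of the domain under consideration is denoted by $\rho$.

\subsection{Quasiconvex Lipschitz domains}

\begin{definition}
An \emph{$L$-graph domain} is a set $\Omega=\{x_d>f(x')\}$ with $f:\R^{d-1}\to\R$ $L$-Lipschitz. It is \emph{$\delta$-convex in a ball $B$} if for each $y\in\partial\Omega\cap B$ there is a unit vector $\nu$ such that
\begin{equation}\label{support}
(x-y)\cdot\nu\le\delta|x-y|\qquad\text{for all }x\in\Omega\cap B.
\end{equation}
\end{definition}

\begin{definition}\label{def:qc}
A bounded domain is \emph{$(L,\delta)$-quasiconvex} if there is $r_0>0$ such that, in each ball $B$ of radius $r_0$ centred on its boundary, it coincides after a rotation with an $L$-graph domain that is $\delta$-convex in $B$.
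\end{definition}

\begin{remark}
A bounded convex domain is $(L,0)$-quasiconvex for some $L$. A domain with local Lipschitz constant $\delta\le1$ is $(1,\delta)$-quasiconvex: take $\nu=-e_d$. Hence a bounded $C^1$ domain is $(1,\delta)$-quasiconvex for every $\delta>0$. The quasiconvex domains of \cite{ZZ} are $(L,\delta)$-quasiconvex for a fixed $L$ and every $\delta>0$.
\end{remark}

For $L$-graph domains, $\Omega_j\to\Omega_\infty$ means locally uniform convergence of the defining functions. If the boundaries meet a fixed compact set, a subsequence converges. For an open convex set $K$, let
\[
\cR(K)=\{b:K+tb\subset K\text{ for all }t\ge0\}
\]
be its recession cone. This cone is closed and convex.

\begin{lemma}\label{geom}
Let $\Omega_j\to\Omega_\infty$ be $L$-graph domains, with $\Omega_j$ $\delta_j$-convex in $B$ and $\delta_j\to0$. For $x_0\in\partial\Omega_\infty\cap B$ define the open cone
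\[
\cT(x_0)=\{t(p-x_0):t>0,\ p\in\Omega_\infty\cap B\}.
\]
\begin{enumerate}
\item[(i)] There is a unit vector $\nu$ with $\nu\cdot b<0$ for all $b\in\cT(x_0)$.
\item[(ii)] If $x_j\to x_0$, $s_j\to0^+$ and $(\Omega_j-x_j)/s_j\to K$, then $K$ is convex and $\cT(x_0)\subset\inter\cR(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y_j\in\partial\Omega_j$ tending to $x_0$, and let $\nu$ be a limit point of the corresponding vectors in \eqref{support}. Then $\nu\cdot b\le0$ on $\cT(x_0)$, and the inequality is strict because the cone is open.

For (ii), let $y\in\partial K$ and choose $y_j$ with $(y_j-x_j)/s_j\to y$. The resulting $\nu$ also satisfies $\nu\cdot(x-y)<0$ for all $x\in K$. So $y$ cannot lie on a segment joining two points of $K$. Nor can it lie on a ray $x+tb$ with $x\in K$, $b\in\cT(x_0)$, $t\geq 0$. Since $y$ was arbitrary, these segments and rays stay in $K$.
\end{proof}

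\subsection{Auxiliary lemmas}

Let $z\in\mathbb C$, and let $B$ be a ball or $\R^d$. A complex-valued $u\in H^1_{\rm loc}(\overline\Omega\cap B)$ is a \emph{Neumann solution} of $\Delta u=zu$ in $\Omega\cap B$ if
\[
\int_\Omega(\nabla u\cdot\nabla\eta+zu\eta)=0\qquad\text{for all }\eta\in C_c^\infty(B).
\]
If $z=0$ and $u$ is real, we call $u$ \emph{Neumann harmonic}. Put $M_u(x,r)=\sup_{\Omega\cap B(x,r)}|u|$.

\begin{lemma}\label{reg}
Let $\Omega$ be an $L$-graph domain and $x\in\overline\Omega$. Let $u$ be a Neumann solution of $\Delta u=zu$ in $\Omega\cap B(x,2r)$, with $|z|r^2\le Z$. Then
\[
M_u(x,r)+r^\alpha[u]_{C^\alpha(\Omega\cap B(x,r))}+r^{1-\frac d2}\|\nabla u\|_{L^2(\Omega\cap B(x,r))}\le Cr^{-\frac d2}\|u\|_{L^2(\Omega\cap B(x,2r))},
\]
where $\alpha=\alpha(d,L)>0$ and $C=C(d,L,Z)$.
\end{lemma}

\begin{proof}
The gradient bound is Caccioppoli's inequality. For the rest, flatten by $x\mapsto(x',x_d-f(x'))$ and reflect evenly. This gives $\operatorname{div}(A\nabla\tilde u)=z\tilde u$ with $A$ real, bounded and elliptic. Moser's estimate applies to the subsolution $|\tilde u|$. The De Giorgi--Nash estimate then applies to the real and imaginary parts of $\tilde u$; see \cite[Chapter 8]{GT}. A covering by smaller balls gives the stated radii.
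\end{proof}

\begin{remark}\label{compact}
Suppose that $\Omega_j\to K$ and $z_j\to z$. Let $u_j$ be locally uniformly bounded Neumann solutions of $\Delta u_j=z_ju_j$ in $\Omega_j\cap B_{R_j}$, with $R_j\to\infty$. By Lemma \ref{reg} there is a function $u$ such that, along a subsequence, $u_j(x_j)\to u(x)$ whenever $\overline\Omega_j\ni x_j\to x$, and $1_{\Omega_j}\nabla u_j\rightharpoonup1_K\nabla u$ in $L^2_{\rm loc}$. Thus $u$ is a Neumann solution of $\Delta u=zu$ in $K$.
\end{remark}

The next lemma is a form of the stability of the Cauchy problem; compare \cite{ARRV}.

\begin{lemma}\label{cauchy}
Let $\Omega$ be an $L$-graph domain and $x\in\partial\Omega$. If $h$ is bounded and Neumann harmonic in $\Omega\cap B(x,2r)$, then
\[
M_h(x,r)\le C\Big(\sup_{\partial\Omega\cap B(x,2r)}|h|\Big)^\gamma M_h(x,2r)^{1-\gamma},
\]
where $C$ and $\gamma\in(0,1)$ depend only on $d$ and $L$.
\end{lemma}

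\begin{proof}
Assume that $x=0$, $r=1$, $|h|\le1$, and $|h|\le t\le1$ on $\partial\Omega\cap B_2$. Let $h_t=\max\{-t,\min\{h,t\}\}$. Test the equation with $\chi h_t$, where $0\le\chi\in C_c^\infty(B_2)$ equals $1$ on $B_{3/2}$. This gives $\int_{\Omega\cap B_{3/2}}|\nabla h_t|^2\le Ct$.

The function $G=(h-h_t)1_\Omega$ belongs to $H^1(B_{3/2})$. By the Neumann condition, $\Delta G=-\operatorname{div}(1_\Omega\nabla h_t)$. So its harmonic replacement $G_0$ in $B_{3/2}$ satisfies $\|G-G_0\|_{L^2}\le C\sqrt t$. Now $G$ vanishes on a ball of radius $c(L)$ inside $B_1$. The three-ball inequality for the harmonic function $G_0$ therefore yields $\|G_0\|_{L^2(B_{5/4})}\le Ct^\gamma$, with $\gamma\le1/2$. The same bound follows for $\|h\|_{L^2(\Omega\cap B_{5/4})}$, and Lemma \ref{reg} finishes the proof.
\end{proof}

\section{Doubling Index}\label{sec:doubling}

From now on $h$ denotes a Neumann harmonic function that does not vanish identically on any nonempty open subset of its domain. For $x\in\overline\Omega$, its doubling index is
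\[
N_h(x,r)=\log\frac{M_h(x,2r)}{M_h(x,r)}.
\]

\begin{theorem}\label{mono}
For $\eps\in(0,1]$ there are $\delta>0$ and $N_0\ge1$, depending only on $d,L,\eps$, with the following property. Let $\Omega$ be an $L$-graph domain, $\delta$-convex in $B(x,8r)$, where $x\in\overline\Omega$. If $h$ is Neumann harmonic in $\Omega\cap B(x,8r)$, then
\[
N_h(x,r)\le\max\{(1+\eps)N_h(x,2r),\,N_0\}.
\]
\end{theorem}

\begin{corollary}\label{three}
Under the assumptions of Theorem \ref{mono},
\begin{equation}\label{threeball}
M_h(x,2r)^3\le e^{N_0}M_h(x,r)M_h(x,4r)^2.
\end{equation}
Moreover, for $y\in\overline\Omega\cap B(x,r/4)$ and integers $i\ge1$,
\begin{equation}\label{shift}
N_h(y,2^{-i}r)\le2^{i+2}\max\{N_h(x,r),N_0\}.
\end{equation}
\end{corollary}

\begin{proof}
Inequality \eqref{threeball} restates $N_h(x,r)\le2N_h(x,2r)+N_0$. Since $B(x,r/4)\subset B(y,r/2)$ and $B(y,r)\subset B(x,2r)$,
\[
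N_h(y,r/2)\le N_h(x,r)+N_h(x,r/2)+N_h(x,r/4)\le7\max\{N_h(x,r),N_0\}.
\]
Now iterate Theorem \ref{mono} at $y$.
\end{proof}

The local form of our main result is as follows.

\begin{theorem}\label{local}
There are $\delta_0,c,C>0$, depending only on $d$ and $L$, with the following property. Let $\Omega$ be an $L$-graph domain, $\delta_0$-convex in $B(x,8r)$, where $x\in\partial\Omega$. If $h$ is Neumann harmonic in $\Omega\cap B(x,8r)$, then
\[
\cH^{d-1}(Z(h)\cap B(x,cr))\le C(N_h(x,r)+1)r^{d-1}.
\]
\end{theorem}

Away from the boundary we use the estimate of Donnelly and Fefferman \cite{DF88}. It is stated in \cite{LMNN,CY} with the $L^2$ doubling index at radius $4r$, and the mean value inequality converts that statement into the following one.

\begin{lemma}\label{DF}
If $h\not\equiv0$ is harmonic in a neighbourhood of $\overline{B(y,8r)}$, then
\[
\cH^{d-1}(Z(h)\cap B(y,r))\le C(d)\big(1+N_h(y,2r)+N_h(y,4r)\big)r^{d-1}.
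\]
\end{lemma}

\section{Blow-up for the Neumann Problem}\label{sec:blowup}

We prove Theorem \ref{mono} through a maximum principle for limits of $\tau^{-1}\log|u|$. Complex Helmholtz equations are allowed because they arise when variables are separated in Theorem \ref{liouville}.

\subsection{Growth profiles and interior maxima}

\begin{definition}
A sequence $(\Omega_j,u_j,\tau_j)$ is \emph{admissible in $B$ with parameter $z$} if the $\Omega_j$ are as in Lemma \ref{geom}, $\tau_j\to\infty$, and $u_j$ is a Neumann solution of $\Delta u_j=\tau_j^2z_ju_j$ in $\Omega_j\cap B$, with $z_j\to z$. Its \emph{profile} is
\[
\Theta(x)=\lim_{s\to0}\limsup_{j\to\infty}\tau_j^{-1}\log M_{u_j}(x,s),\qquad x\in\overline\Omega_\infty\cap B.
\]
\end{definition}

The profile is upper semicontinuous, with values in $[-\infty,\infty]$. For compact $E\subset B$ and continuous $\phi$, a covering argument gives
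\begin{equation}\label{upper}
\limsup_{j\to\infty}\tau_j^{-1}\log\sup_{E\cap\overline\Omega_j}e^{\tau_j\phi}|u_j|\le\sup_{E\cap\overline\Omega_\infty}(\Theta+\phi).
\end{equation}
For each $x_0$ there are a subsequence and points $x_j\in\Omega_j$ such that
\begin{equation}\label{lower}
x_j\to x_0,\qquad\tau_j^{-1}\log|u_j(x_j)|\to\Theta(x_0).
\end{equation}

We shall use the classical Carleman identity. For smooth real $\Phi$ and $z\in\mathbb C$, the operator $P=e^\Phi(\Delta-z)e^{-\Phi}$ has symmetric part $S=\Delta+|\nabla\Phi|^2-\re z$. Its antisymmetric part is $-2\nabla\Phi\cdot\nabla-\Delta\Phi-i\operatorname{Im}z$. Computing their commutator gives, for $w\in C_c^\infty$,
\begin{equation}\label{carleman}
\|Pw\|_2^2\ge\|Sw\|_2^2+\int\Big(4\nabla^2\Phi(\nabla w,\nabla\bar w)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|w|^2\Big).
\end{equation}
The following lemma is a version of H\"ormander's pseudoconvexity criterion \cite[Chapter VIII]{Ho}.

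\begin{lemma}\label{interior}
Let $\Theta$ be the profile of an admissible sequence with parameter $z$. Suppose that $\phi$ is smooth near $x_0\in\Omega_\infty\cap B$ and that $\Theta+\phi$ has a finite local maximum at $x_0$. Put $a=\nabla\phi(x_0)$ and $H=\nabla^2\phi(x_0)$. Then there is $\xi\in\R^d$ with
\[
(i\xi-a)\cdot(i\xi-a)=z,\qquad H(\xi,\xi)+H(a,a)\le0.
\]
Here the dot product is bilinear.
\end{lemma}

\begin{proof}
Subtract $|x-x_0|^4$ and a constant from $\phi$, so that the maximum is strict and equals $0$. Pass to a subsequence as in \eqref{lower}. Let $\chi$ be a cutoff with small support, equal to $1$ near $x_0$, and put
\[
w_j=\frac{\chi e^{\tau_j\phi}u_j}{\|\chi e^{\tau_j\phi}u_j\|_2},\qquad P_j=e^{\tau_j\phi}(\Delta-\tau_j^2z_j)e^{-\tau_j\phi}.
\]
Interior estimates on balls of radius $1/\tau_j$ lose only powers of $\tau_j$. Hence the denominator is at least $e^{-o(\tau_j)}$. By \eqref{upper}, $w_j$ and $\nabla w_j$ are exponentially small outside any neighbourhood of $x_0$. Likewise $\|P_jw_j\|_2$ is exponentially small. Taking the real part of $\langle P_jw_j,w_j\rangle$ shows that $\|\nabla w_j\|_2=O(\tau_j)$.

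Let $\mu_j$ be the image of the probability measure $|\hat w_j|^2d\xi$ under $\xi\mapsto\xi/\tau_j$. Since $w_j$ concentrates at $x_0$, we may freeze the coefficients in $\tau_j^{-2}P_j$, and in \eqref{carleman} divided by $\tau_j^3$. Plancherel's theorem gives
\[
\int|(i\xi-a)\cdot(i\xi-a)-z|^2\,d\mu_j\to0,\qquad\limsup_j\int\big(H(\xi,\xi)+H(a,a)\big)d\mu_j\le0.
\]
The first relation bounds the fourth moments. So a subsequence converges, together with its second moments, to a probability measure on $\{(i\xi-a)\cdot(i\xi-a)=z\}$. The second relation provides $\xi$ in its support.
\end{proof}

\subsection{Control by a boundary layer}

For an $L$-graph domain $\Omega$ and $x\in\Omega$, set
\[
W(x)=\int_{\R^d\setminus\Omega}|x-y|^{-d-1}dy,\qquad g=\log W.
\]
The function $1/W$ is a variant of Davies' mean distance \cite{Da}. The exterior cone condition and differentiation under the integral give
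\begin{equation}\label{Wbounds}
W\asymp\rho^{-1},\qquad|\nabla^kW|\le C_k\rho^{-k-1},\qquad|\nabla^kg|\le C_k\rho^{-k}\quad(k\ge1).
\end{equation}
Let $\cM_\eta(a,c_0)$ be the set of real symmetric matrices $H$ such that
\[
\|H\|\le1/c_0,\qquad H(a,a)\ge c_0,\qquad H\ge-\eta I.
\]

\begin{lemma}\label{weight}
For $\sigma>0$ there is $c_0=c_0(d,L,\sigma)>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $K$ is a convex $L$-graph domain and $B(a,\sigma)\subset\cR(K)$, then $\rho^2\nabla^2g\in\cM_0(a,2c_0)$ throughout $K$.
\item[(ii)] In the setting of Lemma \ref{geom}, suppose that $B(a,\sigma)\subset\cT(x_0)$. For each $\eta>0$ there is $r>0$ such that $\rho_j^2\nabla^2g_j\in\cM_\eta(a,c_0)$ on $\Omega_j\cap B(x_0,r)$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Sigma=S^{d-1}\setminus\cR(K)$. For $\theta\in\Sigma$, the exit time $t_\theta(x)=\sup\{t:x+t\theta\in K\}$ is finite and concave in $x$. In polar coordinates, $W=\int_\Sigma t_\theta^{-1}d\theta$. By Cauchy--Schwarz,
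\[
p:=\frac1W=\inf\Big\{\int_\Sigma t_\theta\,m(\theta)^2d\theta:\int_\Sigma m=1\Big\},
\]
so $p$ is concave. Consequently $\nabla^2g\ge p^{-2}\nabla p\otimes\nabla p$. Since $\rho(x+ta)\ge\sigma t$, concavity also gives
\[
\nabla p(x)\cdot a\ge\lim_{t\to\infty}p(x+ta)/t\ge c\sigma .
\]
Together with \eqref{Wbounds}, this proves (i).

(ii) Otherwise the inclusion fails, along a subsequence, at points $x_j\to x_0$. Then $s_j=\rho_j(x_j)\to0$. By Lemma \ref{geom}, a subsequence of $(\Omega_j-x_j)/s_j$ converges to a domain $K$ as in (i). The matrix $\rho^2\nabla^2g$ is scale invariant. By dominated convergence, its values at $x_j$ tend to its value for $K$ at $0$. This is a contradiction, since $\cM_\eta(a,c_0)$ is a neighbourhood of $\cM_0(a,2c_0)$.
\end{proof}

The next estimate uses no boundary condition.

\begin{lemma}\label{layer}
Given $d,L,a,c_0$ and $Z,A_0\ge0$, there are $\eta,A,T,C>0$ with the following property. Let $\Omega$ be an $L$-graph domain with $0\in\partial\Omega$. Let $R\ge T$, and assume that $\rho^2\nabla^2g\in\cM_\eta(a,c_0)$ on $\Omega\cap B_R$. Let
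\[
\psi(x)=a\cdot x+\tfrac\mu2H(x,x),\qquad H\in\cM_\eta(a,c_0),\quad0\le\mu\le\eta/R.
\]
If $\Delta u=zu$ in $\Omega\cap B_R$ with $|z|\le Z$, then $v=e^\psi u$ satisfies, on $\Omega\cap B_{R/8}$,
\begin{equation}\label{layerest}
|v|\le C(1+\rho)^A\Big(\sup_{\Omega\cap B_R\cap\{\rho\le T\}}|v|+\frac1R\sup_{\Omega\cap B_R\setminus B_{R/2}}(1+\rho)^{-A_0}|v|\Big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider a point $x_1\in\Omega\cap B_{R/8}$ with $\rho(x_1)>T$. Let $y$ be a nearest boundary point, so that $|y|<R/4$. With $A_1=\max\{A_0,1/\eta\}$, put
\[
\Phi=\psi+A_1g-(d+1)\log|x-y|,\qquad\omega=\mu+A_1W^2.
\]
Since $|x-y|\ge\rho(x)$, the Hessian of the last term of $\Phi$ is $O(\rho^{-2})=O(\eta\omega)$. Choose $T\ge100$ large in terms of $\eta$ and $A_1$. On $D=\Omega\cap B_R\cap\{\rho>T/4\}$, the hypotheses and \eqref{Wbounds} give
\begin{gather*}
\omega\le1,\qquad|\nabla\Phi-a|\le C\eta,\qquad|\Delta^2\Phi|+|\Delta\omega|\le\eta\omega,\\
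\|\nabla^2\Phi\|\le C\omega,\qquad\nabla^2\Phi\ge-C\eta\omega I,\qquad\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\ge(c-C\eta)\omega .
\end{gather*}
Here $c$ and $C$ are independent of $\eta\le1$. For $w\in C_c^\infty(D)$,
\[
\int\omega|\nabla w|^2=-\re\int\omega\bar w\Delta w+\frac12\int|w|^2\Delta\omega\le\|Sw\|_2^2+C\int\omega|w|^2.
\]
Thus \eqref{carleman} yields $\|Pw\|_2^2\ge(1-C\eta)\|Sw\|_2^2+(c-C\eta)\int\omega|w|^2$. We fix $\eta$ small and obtain
\begin{equation}\label{coercive}
\|\omega^{1/2}w\|_2\le C\|Pw\|_2.
\end{equation}

Take $\chi\in C_c^\infty(D\cap B_{3R/4})$ equal to $1$ on $\Omega\cap B_{2R/3}\cap\{\rho>T/2\}$, with $\|\chi\|_{C^2}\le C$. Apply \eqref{coercive} to $w=e^\Phi\chi u$. The function $Pw=e^\Phi(2\nabla\chi\cdot\nabla u+u\Delta\chi)$ is supported where $\rho\le T/2$ or $|x|\ge2R/3$. By the interior gradient estimate,
\[
|Pw(x)|\le C\rho(x)^{-A_1}|x-y|^{-d-1}\sup_{B(x,1)}|v|.
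\]
The $L^2$ norm of $|x-y|^{-d-1}$ is at most $C$ on $D$, and at most $C/R$ outside $B_{2R/3}$. So $\|Pw\|_2$ is bounded by a constant times the bracket in \eqref{layerest}. On the other hand, local boundedness in $B(x_1,1)$ gives
\[
\|\omega^{1/2}w\|_2\ge c\,\rho(x_1)^{-A_1-d-2}|v(x_1)|.
\]
This proves the lemma with $A=A_1+d+2$.
\end{proof}

\begin{proposition}\label{boundary}
Let $\Theta$ be the profile of an admissible sequence with parameter $z$. Suppose that $\phi$ is smooth near $x_0\in\partial\Omega_\infty\cap B$, that $\nabla\phi(x_0)\in\cT(x_0)$, and that $\Theta+\phi$ has a finite local maximum at $x_0$ relative to $\overline\Omega_\infty$.

Then there are a convex $L$-graph domain $K$ with $\cT(x_0)\subset\inter\cR(K)$, a vector $a\in\cT(x_0)$, and a Neumann solution $u\not\equiv0$ of $\Delta u=zu$ in $K$ such that, for some $A,C\ge0$,
\begin{equation}\label{decay}
|u(x)|\le C(1+\rho(x))^Ae^{-a\cdot x}\qquad(x\in K).
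\end{equation}
\end{proposition}

\begin{proof}
After translating each $\Omega_j$ and shrinking $B$ slightly, we may assume that $x_0=0\in\partial\Omega_j$. We normalize so that $\phi(0)=\Theta(0)=0$. Let $\nu$ be as in Lemma \ref{geom}(i). Choose $t>0$ so small that $a=\nabla\phi(0)+t\nu\in\cT(0)$. Choose $m\ge1$ with $\phi(x)\ge\nabla\phi(0)\cdot x-(m-1)|x|^2$ near $0$.

Take $c_0$ from Lemma \ref{weight}(ii), decreased so that $c_0\le\min\{1,(a\cdot\nu)^2/2\}$. Take $\eta,A,T$ from Lemma \ref{layer}, with $A_0=0$ and $Z=|z|+1$. For large $\beta$, the matrix $H=\nu\otimes\nu-(m/\beta)I$ lies in $\cM_\eta(a,c_0)$. Put
\[
\tilde\phi(x)=a\cdot x+\beta H(x,x)=\nabla\phi(0)\cdot x+t\,\nu\cdot x+\beta(\nu\cdot x)^2-m|x|^2.
\]
Near $0$ we have $\nu\cdot x\le0$ on $\overline\Omega_\infty$. Hence, for small $r$,
\begin{equation}\label{strict}
\Theta+\tilde\phi\le-|x|^2\qquad\text{on }\overline\Omega_\infty\cap\overline B_r.
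\end{equation}
We also take $r\le\eta/(2\beta)$, and small enough for Lemma \ref{weight}(ii). For large $j$, Lemma \ref{layer} then applies in $\tau_j\Omega_j$, with $R=r\tau_j$ and $\mu=2\beta/\tau_j$, to
\[
v_j(X)=e^{\psi_j(X)}u_j(X/\tau_j),\qquad\psi_j(X)=\tau_j\tilde\phi(X/\tau_j).
\]

By \eqref{upper} and \eqref{strict}, for each $s\in(0,r)$ and all large $j$,
\begin{equation}\label{far}
|v_j(X)|\le e^{-s^2\tau_j/2}\qquad\text{if }s\tau_j\le|X|\le r\tau_j.
\end{equation}
By \eqref{lower}, along a subsequence $|v_j(X_j)|\ge e^{-o(\tau_j)}$ at some points $X_j=o(\tau_j)$. Let $S_j$ be the first supremum in \eqref{layerest}. The second supremum is exponentially small, and $\rho\le r\tau_j$. Therefore $S_j\ge e^{-o(\tau_j)}$, and
\[
|v_j|\le C(1+\rho)^AS_j\qquad\text{on }\tau_j\Omega_j\cap B_{r\tau_j/8}.
\]

Choose $Y_j\in\tau_j\Omega_j\cap B_{r\tau_j}$ with $\rho(Y_j)\le T$ and $|v_j(Y_j)|\ge S_j/2$. By \eqref{far}, $Y_j=o(\tau_j)$. Hence $\psi_j(Y_j+X)-\psi_j(Y_j)\to a\cdot X$ locally uniformly. A subsequence of $\tau_j\Omega_j-Y_j$ converges to a domain $K$, which has the stated properties by Lemma \ref{geom}. By Remark \ref{compact}, the functions
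\[
X\mapsto u_j\big((Y_j+X)/\tau_j\big)\big/u_j(Y_j/\tau_j)
\]
subconverge to a Neumann solution $u$ in $K$ that satisfies \eqref{decay} and $u(0)=1$.
\end{proof}

\subsection{A Liouville theorem in convex domains}

\begin{theorem}\label{liouville}
Let $d\ge1$, let $K\subsetneq\R^d$ be a convex domain, and let $a\in\inter\cR(K)$ and $z\in\mathbb C$. Every Neumann solution of $\Delta u=zu$ in $K$ that satisfies \eqref{decay} is zero.
\end{theorem}

Steps 3 and 4 below follow the pattern of Froese and Herbst \cite{FH}: first prove decay faster than every exponential, then exclude it.

\begin{proof}
The set $K$ is a Lipschitz graph domain in the direction $a$. We may assume that $0\in\partial K$, and we use induction on $d$. For $d=1$, $u$ is a multiple of $\cosh(\sqrt z\,x)$ on a half-line. This function does not tend to zero at infinity, because $\cosh2t=2\cosh^2t-1$. Now let $d\ge2$, and suppose that $u\not\equiv0$.

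\medskip\noindent\emph{Step 1: the case where $K$ contains a line.}
Let $\theta$ be the direction of the line. Then $K$ is invariant under translations along $\theta$. Denote the exponent in \eqref{decay} by $A_0$. Let $\mathcal X\ne\{0\}$ be the space of all Neumann solutions of $\Delta w=zw$ in $K$ that satisfy \eqref{decay} with this exponent and some constant. Lemma \ref{weight}(i) and Lemma \ref{layer}, with $\mu=0$ and $R\to\infty$, give $A,T,C$ such that
\begin{equation}\label{norm}
|w(x)|\le C\|w\|(1+\rho(x))^Ae^{-a\cdot x},\qquad\|w\|:=\sup_{\rho\le T}e^{a\cdot x}|w|,
\end{equation}
for every $w\in\mathcal X$. In particular, $\|\cdot\|$ is a norm.

Difference quotients of $w$ along $\theta$ are Neumann solutions. Applying Lemma \ref{reg} to $w$ and then to them, we see that $\partial_\theta w$ is a Neumann solution with $|\partial_\theta w(x)|\le CM_w(x,1)$. So $\partial_\theta$ maps $\mathcal X$ to itself, and it is bounded by \eqref{norm}. Let $\zeta$ be a boundary point of its spectrum on the completion of $\mathcal X$. Then $\zeta$ is an approximate eigenvalue: there are $w_j\in\mathcal X$ with $\|w_j\|=1$ and $\|\partial_\theta w_j-\zeta w_j\|\to0$.

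Choose $x_j\in K$ with $\rho(x_j)\le T$ and $e^{a\cdot x_j}|w_j(x_j)|\ge1/2$. Along a subsequence, $K-x_j$ converges to a convex domain $\tilde K$ with $\cR(K)\subset\cR(\tilde K)$. By \eqref{norm} and Remark \ref{compact}, $e^{a\cdot x_j}w_j(x_j+\cdot)$ subconverges to a nonzero Neumann solution $U$ in $\tilde K$ that satisfies \eqref{decay}. Applying \eqref{norm} to $\partial_\theta w_j-\zeta w_j$ shows that $\partial_\theta U=\zeta U$.

Write $\tilde K=\R\theta+K'$ with $K'\subsetneq\theta^\perp$, so that $U(t\theta+y)=e^{\zeta t}U_0(y)$. Then $U_0$ is a nonzero Neumann solution of $\Delta U_0=(z-\zeta^2)U_0$ in $K'$. It satisfies \eqref{decay} with $a$ replaced by its projection onto $\theta^\perp$, which lies in $\inter\cR(K')$. This contradicts the induction hypothesis. So the theorem holds for all convex domains in $\R^d$ that contain a line.

\medskip\noindent\emph{Step 2: maxima of profiles at infinity.}
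From now on $K$ contains no line. Thus $\cC=\cR(K)$ satisfies $\cC\cap(-\cC)=\{0\}$. If $R_j\to\infty$, then $K/R_j\to\inter\cC$. Write $\kappa(z)=|\re\sqrt z|$. We claim:

\begin{quote}
$(*)$ Let $\Theta$ be the profile of an admissible sequence in $B_2$, with domains $K/R_j$ and parameter $z'$. Let $b\in\inter\cC$ and $t>0$. If $\Theta+b\cdot x+t|x|$ has a finite local maximum at a unit vector $x_0\in\cC$, then $|b|+t=\kappa(z')$.
\end{quote}

The gradient of the weight at $x_0$ is $b+tx_0$. If $x_0\in\partial\cC$, this vector lies in $\cT(x_0)$, and $\pm x_0\in\overline{\cT(x_0)}$. Proposition \ref{boundary} then produces a nonzero solution satisfying \eqref{decay} in a convex domain that contains a line. This contradicts Step 1.

So $x_0$ is an interior point. The Hessian of the weight there is $t(I-x_0\otimes x_0)$. Lemma \ref{interior} forces both $b$ and $\xi$ to be parallel to $x_0$. Since $\cC\cap(-\cC)=\{0\}$, we have $b=|b|x_0$. Writing $\xi=\sigma x_0$, we get $z'=(|b|+t-i\sigma)^2$, which proves $(*)$.

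\medskip\noindent\emph{Step 3: $u$ decays faster than every exponential.}
The sequence $(K/j,u(j\,\cdot),j)$ is admissible with parameter $z$. Its profile equals
\[
\Theta(x)=\limsup_{R\to\infty,\ y\to x,\ Ry\in K}R^{-1}\log|u(Ry)|.
\]
It is homogeneous of degree one, and $\Theta(x)\le-a\cdot x$. Suppose that it is not identically $-\infty$ on $\cC\cap S^{d-1}$. Then
\[
t(b)=-\max_{x\in\cC\cap S^{d-1}}(\Theta(x)+b\cdot x)
\]
is finite and continuous in $b$. By homogeneity and $(*)$,
\begin{equation}\label{dichotomy}
b\in\inter\cC,\quad t(b)>0\quad\Longrightarrow\quad t(b)=\kappa(z)-|b|.
\end{equation}
Choose a vector $\theta$ with $\theta\cdot x>0$ on $\cC\setminus\{0\}$, so short that $b_0=a-\theta\in\inter\cC$. Then $t(b_0)>0$, and hence $\kappa(z)>|b_0|$. By \eqref{dichotomy}, for $0<s\le1$ the number $t(sb_0)$ is either nonpositive or at least $\kappa(z)-|b_0|$. Continuity excludes the first alternative, so $t(0)>0$.

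Thus $u$ decays exponentially in $|x|$, and $u\in H^1(K)$ by Lemma \ref{reg}. Testing with $\bar u$ gives $z\|u\|_2^2=-\|\nabla u\|_2^2$. Therefore $z\le0$ and $\kappa(z)=0$, a contradiction. We conclude that $\Theta=-\infty$ on $\cC\cap S^{d-1}$. By compactness, $|x|^{-1}\log|u(x)|\to-\infty$ as $|x|\to\infty$ in $K$.

\medskip\noindent\emph{Step 4: conclusion.}
Take $b\in\inter\cC$ with $|b|=1/2$, and put $\phi(x)=b\cdot x+|x|$. By Step 3, $e^{j\phi}|u|$ attains its maximum over $\overline K$ at some $x_j$. Since $u$ is bounded, $\liminf\phi(x_j)\ge\phi(y)$ whenever $u(y)\ne0$. By analyticity there are such points $y$ arbitrarily far out. So $R_j=|x_j|\to\infty$. Set
\[
\tau_j=jR_j,\qquad u_j(x)=e^{-j\phi(x_j)}u(R_jx)/u(x_j).
\]
Then $\Delta u_j=\tau_j^2(z/j^2)u_j$, so $(K/R_j,u_j,\tau_j)$ is admissible with parameter $0$. Moreover $e^{\tau_j\phi}|u_j|\le1$, with equality at $x_j/R_j$. Its profile therefore satisfies $\Theta+\phi\le0$, with equality at a unit vector. Now $(*)$ gives $3/2=\kappa(0)=0$, which is absurd.
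\end{proof}

\subsection{Proof of Theorem \ref{mono}}

Suppose that the theorem fails for some $\eps$. After rescaling, there are $L$-graph domains $\Omega_j$, $(1/j)$-convex in $B_8$, with $0\in\overline\Omega_j$, and functions $h_j$ such that
\[
N_{h_j}(0,1)>\max\{(1+\eps)N_{h_j}(0,2),\,j\},\qquad M_{h_j}(0,4)=1.
\]
If $B_8\subset\Omega_j$, replace $\Omega_j$ by $\{x_d>-8\}$. We may then assume that $\Omega_j\to\Omega_\infty$. With $\tau_j=N_{h_j}(0,1)+N_{h_j}(0,2)$, we have an admissible sequence with parameter $0$. Its profile satisfies $\Theta\le0$ in $B_4$ and $\Theta\le-1$ in $B_1$. By \eqref{upper}, there is $x_*\in\overline\Omega_\infty\cap\overline B_2$ with
\[
\Theta(x_*)\ge-\frac1{2+\eps}=:-\frac12+3\eta .
\]
Here $\eta>0$, and necessarily $|x_*|\ge1$.

Let $\phi_0=1-\log_4|x|$, so that $(\Theta+\phi_0)(x_*)\ge3\eta$. Choose $s_1<1$ and $s_2<4$ so close to $1$ and $4$ that $\Theta+\phi_0\le\eta$ on the spheres $|x|=s_1$ and $|x|=s_2$. For $p\in\Omega_\infty$ close to $0$ and small $\sigma>0$, put
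\[
\phi(x)=1-\log_4|x-p|+\sigma\log^2|x-p|.
\]
On the annulus $s_1\le|x|\le s_2$ we have $|\phi-\phi_0|\le\eta/2$, and $\nabla\phi(x)$ is a positive multiple of $p-x$. So $\Theta+\phi$ has a finite local maximum at a point $x_0\in\overline\Omega_\infty$ of the open annulus.

If $x_0\in\partial\Omega_\infty$, then $\nabla\phi(x_0)\in\cT(x_0)$, and Proposition \ref{boundary} contradicts Theorem \ref{liouville}. If $x_0\in\Omega_\infty$, Lemma \ref{interior} gives $\xi\perp a$ with $|\xi|=|a|\ne0$ and $H(\xi,\xi)+H(a,a)\le0$. But for this radial weight,
\[
H(\xi,\xi)+H(a,a)=\frac{2\sigma|a|^2}{|x_0-p|^2}>0.
\]
Both cases are impossible. \qed

\section{Nodal Sets near the Boundary}\label{sec:nodal}

\subsection{Boundary cubes}

Let $\Omega=\{x_d>f(x')\}$ be an $L$-graph domain. For a closed cube $Q\subset\R^{d-1}$ of side $s=s(Q)$, let $\Gamma(Q)$ be the graph of $f$ over $Q$. Let $x_Q\in\Gamma(Q)$ be the point over the centre of $Q$. Put
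\[
\widehat Q=\{x+te_d:x\in\Gamma(Q),\ 0<t\le s\},\qquad Q^+=\{x+te_d:x\in\Gamma(Q),\ s/2<t\le s\}.
\]
Let $\cB_k(Q)$ be the family of the $2^{k(d-1)}$ dyadic subcubes of $Q$ of side $2^{-k}s$. Fix a power of two $\Lambda=\Lambda(d,L)$ such that $\operatorname{diam}\widehat Q\le\Lambda s/8$ for all $Q$.

Let $\eps\in(0,1]$, to be fixed in Lemma \ref{large}, and take $\delta,N_0$ from Theorem \ref{mono}. Assume that $\Omega$ is $\delta$-convex in a ball $B$ and that $h$ is Neumann harmonic in $\Omega\cap B$. We consider only cubes with $B(x,8\Lambda s)\subset B$ for all $x\in\Gamma(Q)$. Define
\[
N^*(Q)=\max\Big\{N_0,\ \sup_{x\in\Gamma(Q)}N_h(x,\Lambda s)\Big\}.
\]
By Theorem \ref{mono},
\begin{equation}\label{child}
N^*(q)\le(1+\eps)^kN^*(Q)\qquad\text{for }q\in\cB_k(Q).
\end{equation}

\begin{lemma}\label{point}
There is $y_Q\in\Gamma(Q)$ with
\[
|h(y_Q)|\ge e^{-C_1N^*(Q)}M_h(x_Q,2\Lambda s),
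\]
where $C_1=C_1(d,L)$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
Since $1+\eps\le2$, a bounded number of applications of Theorem \ref{mono} gives $M_h(x_Q,2\Lambda s)\le e^{CN^*(Q)}M_h(x_Q,s/4)$, with $C=C(d,L)$. By Lemma \ref{cauchy},
\[
M_h(x_Q,s/4)\le C\big(\max_{\Gamma(Q)}|h|\big)^\gamma M_h(x_Q,2\Lambda s)^{1-\gamma}.
\]
Combine these inequalities and use $N^*(Q)\ge1$.
\end{proof}

\subsection{Cubes with large doubling index}

The next lemma is an averaged form of the hyperplane lemma of \cite{Lo1,LMNN}. Averages of this kind also appear in Tolsa's work \cite{To}.

\begin{lemma}\label{large}
There are an integer $k\ge1$ and numbers $\eps,\vartheta\in(0,1)$, depending only on $d$ and $L$, such that
\[
2^{-k(d-1)}\sum_{q\in\cB_k(Q)}N^*(q)\le\vartheta N^*(Q)+2N_0.
\]
\end{lemma}

\begin{proof}
Fix $k\ge4C_1$ and put $p=2^{-k(d-1)}$. Choose $\eps$ with $(1+\eps)^k\le1+p/4$. Take $q_0\in\cB_k(Q)$ with $y_Q\in\Gamma(q_0)$. For $x\in\Gamma(q_0)$ we have $y_Q\in B(x,2^{-k}\Lambda s)$ and $B(x,\Lambda s)\subset B(x_Q,2\Lambda s)$. Hence
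\[
\sum_{i=1}^kN_h(x,2^{-i}\Lambda s)=\log\frac{M_h(x,\Lambda s)}{M_h(x,2^{-k}\Lambda s)}\le C_1N^*(Q).
\]
One term of the sum is at most $N^*(Q)/4$. Applying Theorem \ref{mono} from that scale downwards, for each $x$, we get $N^*(q_0)\le N^*(Q)/2+2N_0$. For the other cubes we use \eqref{child}. Since $(1-p)(1+p/4)+p/2\le1-p/4$, we may take $\vartheta=1-p/4$.
\end{proof}

From now on $\eps$, and with it $\delta$ and $N_0$, is fixed in terms of $d$ and $L$. Iterating Lemma \ref{large} gives, with $C_2=2N_0/(1-\vartheta)$,
\begin{equation}\label{average}
2^{-m(d-1)}\sum_{q\in\cB_m(Q)}N^*(q)\le\vartheta^{m/k}N^*(Q)+C_2\qquad\text{whenever }k\mid m.
\end{equation}

\subsection{Cubes with small doubling index}

\begin{lemma}\label{small}
For each $N_1$ there is $m_1=m_1(d,L,N_1)$ such that, if $N^*(Q)\le N_1$ and $m\ge m_1$, then some $q\in\cB_m(Q)$ satisfies $Z(h)\cap\widehat q=\varnothing$.
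\end{lemma}

\begin{proof}
Choose $q$ with $y_Q\in\Gamma(q)$. For large $m$ and $x\in\widehat q$, Lemmas \ref{reg} and \ref{point} give
\[
|h(x)-h(y_Q)|\le C2^{-m\alpha}M_h(x_Q,2\Lambda s)\le C2^{-m\alpha}e^{C_1N_1}|h(y_Q)|<|h(y_Q)|.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{local}}\label{sec:local}

Let $\delta_0$ be the number $\delta$ fixed above, and let $B=B(x,8r)$. Let $Q_0$ be the cube centred at $x'$ with $\Lambda s(Q_0)=r/2$. Section \ref{sec:nodal} applies to $Q_0$ and to all its dyadic subcubes. We have $\Omega\cap B(x,cr)\subset\widehat Q_0$ for some $c=c(d,L)>0$. By \eqref{shift},
\begin{equation}\label{root}
N^*(Q_0)\le C(N_h(x,r)+1).
\end{equation}

\subsection{Reduction to a sum over cubes}

The sets $Q^+$, for dyadic $Q\subset Q_0$, cover $\widehat Q_0$. Each $Q^+$ is at distance at least $s(Q)/(2\sqrt{1+L^2})$ from $\partial\Omega$. So it can be covered by a bounded number of balls $B(y,t)$ with $y\in Q^+$ and $\overline{B(y,8t)}\subset\Omega\cap B$. Here $t=2^{-i}\Lambda s(Q)$ for a fixed $i=i(d,L)\ge3$. Lemma \ref{DF} and \eqref{shift} give
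\[
\cH^{d-1}(Z(h)\cap Q^+)\le CN^*(Q)|Q|,
\]
where $|Q|=s(Q)^{d-1}$. Call $Q$ \emph{active} if $\widehat Q$ meets $Z(h)$. In view of \eqref{root}, it remains to show that
\begin{equation}\label{packing}
\sum_{Q\subset Q_0\text{ dyadic, active}}N^*(Q)|Q|\le CN^*(Q_0)|Q_0|.
\end{equation}

\subsection{Proof of (\ref{packing})}

Put $N_1=4C_2$. Choose a multiple $m$ of $k$ with $\vartheta^{m/k}\le1/4$ and $m\ge m_1(d,L,N_1)$. Let $p=2^{-m(d-1)}$ and $D=2C_2/p$. Define
\[
F(Q)=\begin{cases}(N^*(Q)+D)|Q|&\text{if $Q$ is active},\\0&\text{otherwise}.\end{cases}
\]
The constant $D$ is chosen so that one inactive subcube compensates for the additive error in \eqref{average}.

Let $Q$ be active. If $N^*(Q)>N_1$, then \eqref{average} gives
\[
\sum_{q\in\cB_m(Q)}F(q)\le\big(\tfrac12N^*(Q)+D\big)|Q|\le\frac{N_1/2+D}{N_1+D}F(Q).
\]
If $N^*(Q)\le N_1$, one cube of $\cB_m(Q)$ is inactive by Lemma \ref{small}. Therefore
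\[
\sum_{q\in\cB_m(Q)}F(q)\le\big(\tfrac14N^*(Q)+C_2+(1-p)D\big)|Q|\le(1-p/2)F(Q).
\]
Subcubes of inactive cubes are inactive. Thus the sums $F_j=\sum_{Q\in\cB_j(Q_0)}F(Q)$ satisfy $F_{j+m}\le\vartheta'F_j$ for some $\vartheta'=\vartheta'(d,L)<1$. Also $F_{j+1}\le2F_j$ by \eqref{child}. It follows that
\[
\sum_{j\ge0}F_j\le CF_0\le CN^*(Q_0)|Q_0|.
\]
This proves \eqref{packing} and Theorem \ref{local}. \qed

\section{Neumann Laplace Eigenfunctions}\label{sec:eigen}

\subsection{The harmonic extension and its doubling index}

Let $\delta(n,L)$ be the constant $\delta_0$ of Section \ref{sec:local} for $d=n+1$. Let $\Omega$ and $u=u_\lambda$ be as in Theorem \ref{main}, and let $r_0$ be as in Definition \ref{def:qc}. By Lemma \ref{reg}, $u$ is continuous on $\overline\Omega$. We normalize it so that $\max|u|=1$. The usual extension
\[
h(x,t)=e^{\sqrt\lambda\,t}u(x)
\]
is Neumann harmonic in $\widetilde\Omega=\Omega\times\R$, and $Z(h)=Z(u)\times\R$. By analyticity, $h$ vanishes on no open set. In each ball of radius $r_0$ centred on $\partial\widetilde\Omega$, the cylinder coincides after a rotation with an $L$-graph domain that is $\delta_0$-convex in that ball: use $(\nu,0)$ in \eqref{support}.

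\begin{lemma}\label{global}
For $0<r\le r_0/16$ and all $X$ in the closure of $\widetilde\Omega$,
\[
N_h(X,r)\le C(\Omega,r)(\sqrt\lambda+1).
\]
\end{lemma}

\begin{proof}
The index does not depend on the last coordinate of $X$, so let $X=(x,0)$. The ball $B(X,8r)$ lies either in $\widetilde\Omega$ or in a ball of radius $r_0$ centred on the boundary. Hence \eqref{threeball} applies; in the first case, take for the graph domain a half-space containing the ball.

Put $m(x)=M_h((x,0),r)$. Since $M_h(X,4r)\le e^{4r\sqrt\lambda}$, we obtain
\[
m(x)\ge e^{-N_0-8r\sqrt\lambda}\,m(y)^3\qquad\text{for }x,y\in\overline\Omega,\ |x-y|\le r.
\]
At a maximum point of $|u|$ we have $m\ge1$. Because $\overline\Omega$ is compact and connected, every point can be reached from there in at most $J(\Omega,r)$ such steps. So $m(x)\ge e^{-C(\sqrt\lambda+1)}$ on $\overline\Omega$, and the lemma follows.
\end{proof}

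\subsection{Proof of Theorem \ref{main}}

Let $r=r_0/16$, and let $c$ be as in Theorem \ref{local}. Cover $\partial\Omega\times[0,1]$ by finitely many balls $B(X,cr)$ centred on it. The uncovered part of $\overline\Omega\times[0,1]$ is a compact subset of $\widetilde\Omega$. Cover it by finitely many balls $B(Y,r')$ with $4r'\le r$ and $\overline{B(Y,8r')}\subset\widetilde\Omega$. Both coverings depend only on $\Omega$.

Apply Theorem \ref{local} to the first family and Lemma \ref{DF} to the second. Lemma \ref{global} bounds all the doubling indices that appear. The set $Z(u)$ is countably $(n-1)$-rectifiable, being the zero set of an analytic function. Therefore
\[
\cH^{n-1}(Z(u))=\cH^n(Z(u)\times[0,1])\le C(\Omega)(\sqrt\lambda+1).
\]
If $\lambda=0$, then $u$ is a nonzero constant and $Z(u)$ is empty. Otherwise $\lambda$ is at least the first positive Neumann eigenvalue of $\Omega$, and the right side is at most $C(\Omega)\sqrt\lambda$. \qed

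\end{document}
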